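\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb E}
\newcommand{\En}{\mathcal E}
\newcommand{\LL}{\mathcal L}
\DeclareMathOperator{\osc}{osc}
\newtheorem{lemma}{Lemma}

\title{The $((1-\rho)t)^{4/3}$ Law for a Tracer on a Crowded\\ Random Manhattan Lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a tracer particle (TP) in a lattice gas of hard-core particles of density $\rho$, with all particles following the frozen arrows of a square random Manhattan lattice. This is Model B of Mej\'ia-Monasterio, Nechaev, Oshanin and Vasilyev, who studied it numerically. We prove that the disorder-averaged mean-squared displacement of the TP lies between two constant multiples of $((1-\rho)t)^{4/3}$. The constants do not depend on the density, and the bounds hold at every time beyond an explicit threshold. The proof has two parts. The first establishes the predicted $t^{4/3}$ law for a single TP, using the fractal geometry of the streamlines. The second shows that crowding acts, up to bounded factors, as a rescaling of time by $1-\rho$. The second part works in any dimension $d\ge2$, and also gives the growth law on the crowded cubic lattice.
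\end{abstract}

\section{Introduction}

A tracer particle (TP) in a disordered medium may be carried by frozen flows, and it may be obstructed by other mobile particles. The first effect tends to speed up its spreading and the second to slow it down. Either one alone can change the growth exponent of the disorder-averaged mean-squared displacement (DA MSD) $\langle\overline{X_t^2}\rangle$. Here the bar is the thermal average and the brackets are the average over disorder.

For randomly oriented layered flows, the DA MSD along the layers grows as $t^{3/2}$ \cite{MdM}. On a random Manhattan lattice both streets and avenues are randomly oriented, and scaling arguments predict $t^{4/3}$ \cite{Redner,BGKPR}. To our knowledge, the best rigorous bounds in the plane are those of Ledger, T\'oth and Valk\'o \cite{LTV}. They concern the Laplace transform and correspond to growth between $t^{5/4}$ and $t^{3/2}$. Recently, Bou-Rabee and Peres proved that the planar walk is transient \cite{BP}, and Nguyen obtained the $t\sqrt{\ln t}$ asymptotics on the cubic lattice \cite{Nguyen}. A sharp power law is also known for certain self-similar incompressible flows with a small Hurst exponent \cite{ABK}, a class that does not include the Manhattan lattice.

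Mobile hard-core obstacles make a TP sub-diffusive in single-file geometry \cite{Harris}. On homogeneous lattices of higher dimension, diffusive behaviour has been established by resolvent methods for symmetric jump rules \cite{KV}, and in many cases for asymmetric ones \cite{SVY,Seth}. These results involve no frozen flow.

The two effects were combined by Mej\'ia-Monasterio, Nechaev, Oshanin and Vasilyev \cite{MNOV}, who placed the TP in a lattice gas (LG) of density $\rho$ on a random Manhattan lattice. The LG particles ignore the arrows in their Model A and obey them in their Model B. For Model B, simulations over a few thousand time steps were fitted by $0.556\,(1-\rho)^{4/3}t^{4/3}$. We know of no rigorous result for either crowded model.

Here we prove both exponents of this fit. Our main result is the following. \emph{There are absolute constants $0<c<C<\infty$ such that in Model B, for every $0\le\rho<1$,}
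\begin{equation}\label{main}
c\,\big((1-\rho)t\big)^{4/3}\le\big\langle\overline{X_t^2}\big\rangle\le C\,\big((1-\rho)t\big)^{4/3}
\qquad\text{\emph{whenever}}\qquad(1-\rho)t\ge\ln\frac{e}{1-\rho}.
\end{equation}

The paper is organised as follows. Section \ref{model} defines the model and relates the DA MSD to a resolvent. Section \ref{single} treats a single TP. Section \ref{crowd} adds the LG particles and completes the proof of \eqref{main}. Section \ref{conc} summarises the results and what remains open.

\section{Model}\label{model}

Each street $y$ of $\mathbb Z^2$ carries an arrow $\zeta_y=\pm1$, and each avenue $x$ an arrow $\eta_x=\pm1$. All arrows are independent and unbiased. Time is continuous, as it is in the infinite-volume limit of the random sequential updating of Ref.~\cite{MNOV}.

We write $\E$ for the average over all randomness, so that the DA MSD is $\E X_t^2$, and $\|\cdot\|_q$ for the associated $L^q$ norm. The positive constants $c,C$ may change from line to line. They may depend on a moment order $q$, but never on $\rho$, on time or on length scales. The sign $\asymp$ means bounded above and below with such constants. Distances are measured in the maximum norm, $Q_r(z)$ is the square of radius $r$ around $z$, and $Q_r=Q_r(0)$. The oscillation $\osc$ of a function is its maximum minus its minimum.

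\subsection{A single tracer particle}

The TP jumps at rate $1/2$ along each of its two outgoing arrows. At $z=(x,y)$ its generator is
\[
Lh(z)=\tfrac12\big[h(z+\zeta_ye_x)+h(z+\eta_xe_y)\big]-h(z).
\]
We call $h$ harmonic where $Lh=0$. The energy $\En(h;A)$ is the sum of the squared increments $(\nabla_eh)^2$ over the bonds $e$ inside $A$. Every site also has two incoming arrows. Hence the adjoint $L^*$ is obtained by reversing the arrows, and for finitely supported $h$,
\begin{equation}\label{sums}
\sum_zLh=0,\qquad-\sum_zh\,Lh=\tfrac14\En(h;\mathbb Z^2).
\end{equation}
For the same reason, any translation-invariant law of the arrows is stationary for the pattern seen from the TP.

A function $u$ of the pattern defines a stationary field $u(z)$, its value on the pattern seen from $z$. For $\lambda>0$ let $u=(\lambda-L)^{-1}\zeta_0/2$ and $u^*=(\lambda-L^*)^{-1}\zeta_0/2$. Multiplying the equation for $u$ by $u$ and averaging gives
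\begin{equation}\label{D0}
D_0(\lambda):=\tfrac12\E[\zeta_0u]=\lambda\E u^2+\tfrac14\E|\nabla u|^2 .
\end{equation}
The same identities hold for $u^*$, with the same $D_0(\lambda)$.

\subsection{The tracer particle on a crowded lattice}

Put $\nu=1-\rho$. The TP starts at the origin, and every other site is occupied independently with probability $\rho$. Each particle attempts jumps according to the rule above, and a jump succeeds if its target is vacant. Let $\sigma_z=1$ if the site at position $z\ne0$ relative to the TP is vacant, and $\sigma_z=0$ otherwise.

Let $\LL$ be the generator of the arrows and vacancies seen from the TP. We use the standard construction of this process \cite{Liggett,KLO}, for which local functions form a core. Each elementary move preserves the product measure, and each site has as many incoming as outgoing arrows. Therefore the initial law is stationary and $\LL^*$ is the generator with reversed arrows.

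The drift of the TP along the $x$-axis is $\Phi=\frac12\zeta_0\sigma_{\zeta_0e_x}$. For $\mu>0$ set $U=(\mu-\LL)^{-1}\Phi$. Keeping only the LG jumps in the Dirichlet form, we have
\begin{equation}\label{Drho}
D_\rho(\mu):=\E[\Phi U]=\mu\E U^2-\E[U\LL U]\ge\mu\E U^2+\tfrac18\sum_{e\not\ni0}\E(U^e-U)^2,
\end{equation}
where $U^e$ is $U$ evaluated after exchanging the occupations at the ends of the bond $e$.

The process $X_s-\int_0^s\Phi$ is a martingale of variance $\nu s/2$. In turn, $\int_0^s\Phi$ equals $U_0-U_s+\mu\int_0^sU$ plus a martingale of variance $-2s\E[U\LL U]$. Taking $\mu=1/t$ gives
\begin{equation}\label{up}
\sup_{s\le t}\E X_s^2\le Ct\,\big(\nu+D_\rho(1/t)\big).
\end{equation}
Conversely, stationarity gives $\int_0^\infty\mu e^{-\mu s}\,\E(\int_0^s\Phi)^2ds=2D_\rho(\mu)/\mu$, so that
\begin{equation}\label{low}
\frac{D_\rho(\mu)}{\mu}\le\int_0^\infty\mu e^{-\mu s}\,\E X_s^2\,ds+\frac{\nu}{2\mu}.
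\end{equation}

\section{Dynamics of a single tracer particle}\label{single}

In this section we show that
\begin{equation}\label{free}
1+D_0(\lambda)\asymp\lambda^{-1/3},\qquad0<\lambda\le1 .
\end{equation}
The arrows have a stream function $\psi(x,y)=g(y)-f(x)$ on the dual lattice, where $f$ and $g$ are the simple random walks with increments $\eta_x$ and $\zeta_y$. A dual step changes $\psi$ by $+1$ if the arrow it crosses points to its right, and by $-1$ otherwise.

The main task is to show that a harmonic function of unit oscillation at scale $r$ has energy at least of order $\sqrt r$. If the energy were much smaller, the level lines of the function would follow contours of $\psi$. These contours are so tortuous that the function would then be too rough at smaller scales. We begin with the contours.

\subsection{Gates for two random walks}

Following a contour of $\psi$ means moving along $f$ and $g$ at equal heights. Pete \cite{Pete} used this picture for corner percolation, and showed that the mean length of a contour grows with its height with exponent $(1+\sqrt{17})/2$. We need a weaker exponent, but for approximate contours and with very high probability, so we give a separate derivation.

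Let $W_i$ and $W'_j$ be integer sequences with steps $\pm1$, whose values we call heights. We use four terms.
\begin{itemize}
\item A \emph{route} is a sequence of index pairs $(i,j)$ with $|W_i-W'_j|\le2$, in which each index changes by at most one per step.
\item A \emph{slope} with levels $[l,l']$ is a stretch of one sequence whose end heights are $l$ and $l'$, in either order, and whose other heights lie strictly between them. We read a slope from its bottom. Its \emph{natural law} has weights proportional to $2^{-\rm length}$, and describes a simple random walk conditioned to reach $l'$ before returning to $l$.
\item A \emph{pair} of order $k$ consists of an inner slope with levels $[l,l+k]$ in one sequence and an outer slope with levels $[l-3,l+k+3]$ in the other. Its rectangle is the product of the two index intervals.
\item A route \emph{climbs} a pair if some part of it stays in the rectangle and runs from one end of the inner slope to the other.
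\end{itemize}

\paragraph{Forks.} Let $m\ge4$, suppose both sequences start below $l-m$, and let $T_n,T'_n$ be their first passage indices at height $n$. We say that $(W,W')$ has a \emph{fork} $(l,m)$ if
\begin{equation}\label{fork}
\min_{[T_l,T_{l+1}]}W=l-m,\qquad\min_{[T'_{l-2},T'_{l+3}]}W'>l-m .
\end{equation}
A fork has two \emph{children}, which are pairs of order $m-3$. Their inner slopes are the first descending and the last ascending slope of $W$ with levels $[l-m+3,l]$ within $[T_l,T_{l+1}]$. Their common outer slope is the slope of $W'$ with levels $[l-m,l+3]$ that ends at $T'_{l+3}$. Forks of $(W',W)$ are defined symmetrically. Forks have three properties.

(F1) \emph{A route that starts with $i\le T_l$, $j<T'_{l+3}$ and reaches $i=T_{l+1}$ climbs both children.} Until $i$ reaches $T_{l+1}$ we have $W_i\le l$, hence $W'_j\le l+2$, hence $j<T'_{l+3}$. During this period $i$ runs through each inner slope from end to end. At the top of such a run $W'_j\ge l-2$, so $j\ge T'_{l-2}$, and by \eqref{fork} $j$ lies in the outer slope. It cannot leave that slope during the run, because $l-m<W'_j<l+3$ throughout.

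(F2) \emph{The rectangles of distinct children have disjoint interiors.} For forks of the same type the inner slopes do not overlap. If children of a fork $(l,m)$ of $(W,W')$ and of a fork $(l',m')$ of $(W',W)$ overlapped, then $T'_{l'}<T'_{l+3}$ and $T_l<T_{l'+3}$, so $|l-l'|\le2$. Then \eqref{fork} would give both $l'-m'>l-m$ and $l-m>l'-m'$.

(F3) \emph{Let $W,W'$ be independent simple random walks, or independent natural slopes. Given a fork $(l,m)$, the two slopes of either child are independent and natural.} Indeed, replacing them by other slopes with the same levels and directions preserves the fork and the rule that selects them, and the weights factorise. This remains true if we also condition on the pieces of $W,W'$ before and after these slopes.

\paragraph{Gates.} Fix a large integer $k_0$. A pair of order $k<k_0$ is its own only \emph{gate}. For $k\ge k_0$, shift the heights so that the inner slope has levels $[0,k]$, and let $W,W'$ be the two slopes in either order. Call a fork \emph{admissible} if $m+3\le l\le k-3$ and neither $W$ after $T_{l+1}$ nor $W'$ after $T'_{l+3}$ returns to height $2$. The gates of the pair are defined recursively as the gates of the children of its admissible forks.

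A climb, read upwards, starts with both heights at most $2$ and ends with both at least $k-2$. So (F1) applies to every admissible fork, and \emph{a route that climbs a pair climbs all its gates}. By (F2), the gates have disjoint interiors.

Let $N_k$ be the number of gates of a pair of order $k$ with independent natural slopes. By gambler's ruin, the first event in \eqref{fork} has probability at least $1/((m+1)(m+2))$, and the second fails with probability at most $5/(m+3)$. Each forbidden return has probability at most $5/l$. There are two types of fork and each fork has two children, so (F3) gives, for $k\ge k_0$,
\[
\E N_k\ge4\sum_{m\ge4}(k-5-m)_+\,\frac{(1-C/m)_+}{m^2}\;\E N_{m-3}.
\]
If $\E N_{m-3}$ is replaced by $(m-3)^\alpha$ with $\alpha>1$, the right-hand side is asymptotic to $4k^\alpha/(\alpha(\alpha-1))$. The equation $\alpha(\alpha-1)=4$ gives Pete's exponent. We take $\alpha=2.55$, for which $\alpha(\alpha-1)<4$. If $k_0$ is large enough, induction yields
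\begin{equation}\label{mean}
\E N_k\ge ck^{2.55},\qquad k\ge1 .
\end{equation}

Each gate contains a step of $W$ and a step of $W'$ between the same two heights, and distinct gates give distinct such couples of steps. After an upward step, a natural slope reaches its top without recrossing that step's levels with probability at least $1/(k+6)$. The number of its steps between two given adjacent heights therefore has $L^q$ norm at most $Ck$. Summing over heights,
\begin{equation}\label{mom}
\|N_k\|_q\le Ck^3\qquad\text{for every }q<\infty .
\end{equation}

\begin{lemma}\label{gates}
Let $W,W'$ be independent two-sided simple random walks with $W_0=W'_0=0$, and let $H$ be a large integer. With probability at least $1-Ce^{-H^c}$, there are at least $H^{2.05}$ gates with disjoint interiors and the following property. They are all climbed by every route that starts with $i,j\le0$, meets only negative heights at negative indices, and reaches $W_i=H$.
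\end{lemma}

\noindent\emph{Proof.} Read the walks from index $0$. Put $k=\lfloor H^{0.68}\rfloor$ and $n=\lfloor H/(5k)\rfloor$. For $0\le b<n$, look for the lowest $l\in[5kb+3k,5kb+4k)$ at which the first condition in \eqref{fork} holds with some $m\in[k,2k]$. If it exists and gives a fork, let $Z_b$ be the number of gates of the first child. Otherwise let $Z_b=0$. By (F1) and (F2), all the gates so counted have the required properties.

The $Z_b$ are independent and identically distributed, since $Z_b$ depends only on the walks between their first passages at $5kb$ and $5k(b+1)$. A fork is found with probability at least $c$, so (F3) and \eqref{mean} give $\E Z_b\ge ck^{2.55}$. By \eqref{mom} with large $q$, we have $\E Z_b^2\le k^{3.01}\E Z_b+1$. The exponential Markov inequality, with $e^{-x}\le1-x+x^2/2$ for $x\ge0$, gives
\[
\mathbb P\Big(\sum_bZ_b\le\tfrac n2\E Z_0\Big)\le\exp\Big(-\frac{n(\E Z_0)^2}{8\E Z_0^2}\Big)\le\exp(-cnk^{-0.46})\le\exp(-cH^{0.007}).
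\]
Finally, $n\E Z_0\ge cH^{2.054}$. \hfill$\square$

\subsection{Approximate contours of the stream function}

From now on $\epsilon=10^{-3}$, and $H\ge H_0$ is an integer, where $H_0$ is a large absolute constant. For an integer $r\ge H^{200}$ put
\[
w=\lfloor\sqrt r\,H^{-1-\epsilon}\rfloor,\qquad s_0=\lfloor r/H^2\rfloor .
\]
We work in the window $[-4r-\frac12,4r+\frac12]$ and let $f,g$ vanish at its left end $x_0$. Let $x_{i+1}$ be the first point after $x_i$ at which $f$ differs from $f(x_i)$ by $w$, and put $F_i=f(x_i)/w$. Define negative indices in the same way to the left of $x_0$. Construct $y_j$ and $F'_j$ from $g$ likewise. Then $F,F'$ are independent simple random walks.

Call the pattern \emph{$H$-regular} at scale $r$ if the following hold.
\begin{itemize}
\item[(R1)] On each interval of the window, of any length $s$, both $f$ and $g$ oscillate by at most $\sqrt s\,(Hr/s)^\epsilon$.
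\item[(R2)] On each such interval of length $s\in\{s_0,r\}$, both oscillate by at least $\sqrt s\,H^{-\epsilon/2}$.
\item[(R3)] The event in Lemma \ref{gates} holds for $W_i=F_{i_0\pm i}-F_{i_0}$ and $W'_j=F'_{j_0\pm j}-F'_{j_0}$, for all $0\le i_0,j_0\le H^3$ and all signs.
\end{itemize}
For $r<H^{200}$ we call every pattern $H$-regular. By the Gaussian bound on the maximum of a walk, (R1) fails with probability at most $\sum_sC(r/s)\exp(-c(Hr/s)^{2\epsilon})$, summed over dyadic $s\le16r$. By the usual bound on confinement to a strip, (R2) fails with probability at most $CH^2\exp(-cH^\epsilon)$. A union bound handles (R3). Thus, uniformly in $r$,
\begin{equation}\label{reg}
\mathbb P(\text{the pattern is not $H$-regular})\le Ce^{-H^c}.
\end{equation}

\begin{lemma}\label{sets}
Let $r\ge H^{200}$ and let the pattern be $H$-regular. There are at most $H^{1+10\epsilon}$ sets $A_n\subset Q_{4r}$, each of at least $r^2H^{-1.95-18\epsilon}$ sites, with the following property. Every dual path in $Q_{3r+1}$ of diameter at least $r$, along which $\osc\psi\le w$, passes within distance $s_0$ of every site of some $A_n$.
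\end{lemma}

\noindent\emph{Proof.} By (R1), a step of $F$ or $F'$ in the window occupies a length at least $rH^{-2-9\epsilon}$, and a slope of height $H$ occupies at least $rH^{-4.1\epsilon}$. So the window holds fewer than $H^3$ steps. For each integer $b$, it also holds at most $M=\lfloor H^{5\epsilon}\rfloor$ slopes of either walk with levels of the form $[b+aH,b+(a+1)H]$, $a\in\mathbb Z$.

Map a point of the path in $[x_i,x_{i+1})\times[y_j,y_{j+1})$ to $(i,j)$. There $|f-wF_i|<w$ and $|g-wF'_j|<w$. After adding a suitable integer to $F'$, the image is therefore a route. By (R2), the range of $F$ along it is at least $4H$. Shift both heights by a multiple of $H$ and, if necessary, reverse time. We may then keep a part of the route that goes from $F=-2H$ to $F=H$.

We now find an entry point of the kind required in Lemma \ref{gates}. For $0\le k\le2M+1$, let $\gamma_k$ be the part of this route from its last visit to $F=-2H+5k$ onwards. Let $I_k,J_k$ be its index ranges. These intervals decrease with $k$. Both starting heights of $\gamma_k$ are below all heights on $\gamma_{k+1}$, so its starting indices lie outside $I_{k+1}$ and $J_{k+1}$. The total number of slopes with levels $[-H,0]$ in $I_k$ and $J_k$ is non-increasing and at most $2M$. Choose $k$ so that this number is the same for $k$ and $k+1$.

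Orient each index axis so that the start of $\gamma_k$ precedes $I_{k+1}$, respectively $J_{k+1}$. The starting heights are below $-H$. No index of $I_k$ or $J_k$ before the start has a non-negative height, since that would produce an additional slope. Let $i_0,j_0$ be the first indices after the start with height $0$. By (R3), $\gamma_k$ climbs a family of at least $H^{2.05}$ gates that depends only on $i_0,j_0$ and the orientations.

Each of $i_0,j_0$ is the top of a slope of height $H$, which also fixes the orientation. For $i_0$ the levels of this slope are multiples of $H$. There are thus at most $M\cdot HM\le H^{1+10\epsilon}$ families.

For each family that occurs, let $A_n$ consist of the sites in the rectangles $[x_{i_1},x_{i_2}]\times[y_{j_1},y_{j_2}]$ corresponding to its gates. These rectangles have disjoint interiors and area at least $r^2H^{-4-18\epsilon}$ each. For each gate, the path meets $[x_{i_1},x_{i_2+1}]\times[y_{j_1},y_{j_2+1}]$, on whose sides $f$ and $g$ oscillate by at most $(k_0+9)w$. By (R2) these sides are shorter than $s_0$. \hfill$\square$

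\subsection{Level lines of harmonic functions}

Put $\beta=3/4-\epsilon$ and $o_s(z)=\osc_{Q_s(z)}h$. The next argument tests the equation with nonlinear functions of $h$ and uses regularity to bound a flux. These ideas come from the theory of rough transport \cite{DL,CET}.

\begin{lemma}\label{dich}
Let $2-\epsilon\le p<2$ and let the pattern be $H$-regular at scale $r$. If $h$ is harmonic in $Q_{8r}$ and $\osc_{Q_r}h=1$, then at least one of the following fails:
\begin{gather}
\En:=\En(h;Q_{8r})\le H^{-360}\sqrt r,\label{h1}\\
\sum_{z\in Q_{4r}}o_s(z)^p\le r^2(s/r)^{\beta p}\quad\text{for all integers }1\le s\le r/H.\label{h2}
\end{gather}
\end{lemma}

\noindent\emph{Proof.} Suppose both hold. Cauchy--Schwarz along a path gives $1\le4r\En$, so \eqref{h1} forces $r\ge H^{200}$. We may assume that $h$ has minimum $0$ and maximum $1$ on $Q_r$.

\emph{Level lines.} Take $a\in(0,1)$ which is not a value of $h$. Call a bond \emph{cut} if the values at its ends lie on opposite sides of $a$. The dual edges crossing cut bonds form a graph with even degrees. This graph has no cycle in $Q_{4r}$. To see this, suppose a cycle encloses a site with, say, $h>a$. At a maximum of $h$ among the enclosed sites, harmonicity forces both outgoing neighbours to be enclosed and maximal. Following a street then leads to a contradiction. Since some bond of $Q_r$ is cut, there is a self-avoiding dual path $\Gamma_a$, crossing only cut bonds, from $Q_{r+1}$ to its first exit from $Q_{3r}$. We shall show that for most $a$ it is an approximate contour.

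Fix a smooth bump function $\varphi$ supported in $[-1,1]$, which increases to $\varphi(0)=1$ and then decreases. Put $\delta=H^{-120}$ and $\chi=\varphi((h-a)/\delta)$. Along a dual path, let $\int\chi\,d\psi$ be the sum of the increments of $\psi$, each weighted by $\chi$ at the head of the arrow crossed. The anticlockwise integral around a site $z$ is exactly $2L\chi(z)$. Taylor's formula and $Lh=0$ therefore give, for every simple loop in $Q_{4r}$,
\begin{equation}\label{loop}
\Big|\oint\chi\,d\psi\Big|\le2\sum_{z\in Q_{4r}}|L\chi(z)|\le C\delta^{-2}\En .
\end{equation}

\emph{A grid.} Let $\ell=\lceil r/H^3\rceil$. Within $Q_{7r/2}$, take the square grid of dual lines with spacing $\ell$, translated diagonally by a uniform random shift in $\{0,\dots,\ell-1\}$. Cover each line by consecutive blocks $B$ of $s$ steps, and let $\osc_B$ refer to the sites within distance $1$ of $B$. Then $\osc_Bh\le o_{2s}(z)$ for each of the $s$ sites $z$ along one side of $B$. By \eqref{h2} and H\"older's inequality, for $2s\le r/H$ the average over the shift satisfies
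\begin{equation}\label{blocks}
\operatorname{av}\sum_{|B|=s}\osc_Bh\le\frac{C}{s\ell}\sum_{z\in Q_{4r}}o_{2s}(z)\le CH^3(s/r)^{-0.26}.
\end{equation}
By (R1), $\psi$ oscillates along a block by at most $\Omega(s)=H\sqrt r\,(s/r)^{0.49}$.

Take nested dyadic blocks up to the length $s_*\in[\delta r,2\delta r)$. As in Young's estimate \cite{Young}, write the weight $\chi$ of a step as the minimal weight on its largest block, plus the successive differences of the minimal weights on its smaller blocks. Each difference is constant on a block and is at most the oscillation on the parent block. For every straight segment $S$ of the grid this gives
\[
\Big|\int_S\chi\,d\psi\Big|\le\Omega(s_*)\sum_{|B|=s_*}\min_B\chi+2\sum_{s\le s_*\ {\rm dyadic}}\Omega(s)\sum_{|B|=s}\osc_B\chi ,
\]
where the sums run over the whole grid. Now $\int\chi(z)\,da\le2\delta$ and $\int\osc_B\chi\,da\le2\osc_Bh$, and there are at most $CH^3/\delta$ largest blocks. By \eqref{blocks}, the right-hand side has mean at most $CH^4\delta^{0.23}\sqrt r\le CH^{-23}\sqrt r$ over $a$ and the shift.

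Next, call a block of length $\lceil rH^{-40}\rceil$ \emph{marked} if $h$ takes values on both sides of $a$ within distance $1$ of it. By \eqref{blocks}, the mean number of marked blocks is at most $CH^{13.4}$. Finally, $\int\sum_{e\ \rm cut}|\nabla_eh|\,da\le\En$, where the sum is over bonds of $Q_{8r}$. By Markov's inequality there is a set of \emph{good} levels $a$, of measure at least $1/2$, for each of which some shift gives
\begin{equation}\label{good}
\max_S\Big|\int_S\chi\,d\psi\Big|\le H^{-22}\sqrt r,\qquad\#\{\text{marked blocks}\}\le H^{14},\qquad\sum_{e\ \rm cut}|\nabla_eh|\le H\En .
\end{equation}

\emph{Good level lines are approximate contours.} Consider the arc of $\Gamma_a$ between two consecutive visits to the grid. Either it is a single step along the grid, or it crosses one cell and can be closed into a simple loop by at most four straight segments. On a cut bond $e$ we have $|1-\chi|\le C\delta^{-1}|\nabla_eh|$. By \eqref{loop}, \eqref{good} and \eqref{h1}, the values of $\psi$ at the ends of the arc differ by at most
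\[
4H^{-22}\sqrt r+C(\delta^{-2}+H\delta^{-1})\En\le5H^{-22}\sqrt r .
\]
All visits to the grid occur in marked blocks. The values of $\psi$ at these visits are thus covered by $H^{14}$ intervals of length $CH^{-18.6}\sqrt r$. As they change only in the small steps just bounded, their total range is at most $CH^{-4.6}\sqrt r$. Within a cell, $\psi$ varies by at most $CH^{-1.49}\sqrt r$, by (R1). Hence $\osc_{\Gamma_a}\psi\le w$ for every good $a$.

\emph{Counting.} Lemma \ref{sets} assigns a set $A_n$ to each good level. Let $m_n$ be the measure of the levels assigned to $A_n$, so that $\sum_nm_n\ge1/2$. If $z\in A_n$, all these levels lie between the extreme values of $h$ on $Q_{2s_0}(z)$. So $o_{2s_0}(z)\ge\sum_{n:\,z\in A_n}m_n$, and by convexity,
\[
\sum_{z\in Q_{4r}}o_{2s_0}(z)^p\ge\sum_n|A_n|\,m_n^p\ge r^2H^{-1.95-18\epsilon}\cdot\tfrac14H^{-1-10\epsilon}=\tfrac14r^2H^{-2.978}.
\]
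Since $2\beta p\ge2.994$, the bound \eqref{h2} makes the same sum at most $4r^2H^{-2.994}$. This is impossible for large $H_0$. \hfill$\square$

\subsection{Oscillations and the Green function}

Let $K_r(z)$ be the smallest number such that every $h$ harmonic in $Q_{8r}(z)$ satisfies
\begin{equation}\label{K}
\osc_{Q_r(z)}h\le K_r(z)\,r^{-1/4}\,\En(h;Q_{8r}(z))^{1/2}.
\end{equation}
This plays the role of the coarse-grained Poincar\'e inequalities of homogenisation theory (compare \cite{ABK}). The law of $K_r(z)$ does not depend on $z$, and trivially $K_r\le2r^{3/4}$. We claim that
\begin{equation}\label{Kmom}
\sup_r\|K_r\|_q<\infty\qquad\text{for every }q<\infty .
\end{equation}

It suffices to take $q$ so large that $p$, defined by $1/p=1/2+1/q$, is at least $2-\epsilon$. Let $H_*$ be the least $H\ge H_0$ for which the pattern is $H$-regular at scale $r$. Let $\bar K_s^{\,q}$ be the spatial average of $K_s(z)^q$ over $Q_{4r}$. Take $h$ as in Lemma \ref{dich}. For $s\le r/2$, inequality \eqref{K} at scale $s$ and H\"older's inequality give
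\[
\Big(r^{-2}\sum_{z\in Q_{4r}}o_s(z)^p\Big)^{1/p}\le C\bar K_s\,(s/r)^{3/4}(\En/\sqrt r)^{1/2},
\]
because each bond lies in at most $Cs^2$ of the squares $Q_{8s}(z)$. Apply Lemma \ref{dich} with $H=H_*$. If \eqref{h1} fails, then $(\En/\sqrt r)^{-1/2}\le H_*^{180}$. If \eqref{h2} fails, round the offending $s$ up to a power of two to get $(\En/\sqrt r)^{-1/2}\le C(s/r)^\epsilon\bar K_s$. Therefore
\[
K_r(0)\le H_*^{180}+C\sum_{s\le2r/H_0\ {\rm dyadic}}(s/r)^\epsilon\bar K_s ,
\]
with $C$ independent of $H_0$ and $q$. Choose $H_0$ so that the coefficients of the $\bar K_s$ sum to at most $1/2$. We have $\|\bar K_s\|_q=\|K_s\|_q$, and by \eqref{reg} all moments of $H_*$ are bounded uniformly in $r$. Induction on $r$ proves \eqref{Kmom}.

Let $G_r$ be the inverse of $-L$ on $Q_r$, with zero values outside. We next show that its operator norm on $\ell^2$ obeys
\begin{equation}\label{G}
\big\|\,\|G_r\|_{\rm op}\big\|_q\le Cr^{3/2}\qquad\text{for every }q<\infty .
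\end{equation}
Take a power of two $R\in[100r^2,200r^2)$, and let $h=G_R(\cdot,0)\ge0$. Suppose $h$ has minimum $a$ and maximum $b$ on a set $A$. Let $\theta$ be the convex $C^1$ function that vanishes below $a$ and has $\theta''=1_{[a,b]}$. Expand $\sum_zL[\theta(h)]=0$ by Taylor's formula. The linear terms sum to $-\theta'(h(0))\ge-(b-a)$. The remainders are non-negative, and those of the bonds in $A$ sum to $\frac14\En(h;A)$. Hence
\begin{equation}\label{band}
\En(h;A)\le4\osc_Ah .
\end{equation}
In particular $(\max h)^2\le CR\,\En(h;\mathbb Z^2)\le CR\max h$, so $h\le CR$.

For dyadic $s\ge2$ let $O_s$ be the oscillation of $h$ on $\{s\le|z|\le2s\}$. Put $O_1=\osc_{Q_2}h$ and $O_{1/2}=0$. For $100\le s\le R/8$, cover the annulus by a bounded number of overlapping squares of radius $\lfloor s/100\rfloor$, and apply \eqref{K} and \eqref{band}. For $s<100$, use $\osc\le C\En^{1/2}$ in place of \eqref{K}. By \eqref{Kmom} and H\"older's inequality, the numbers $b_s=\sqrt s\,\|O_s\|_q$ satisfy
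\[
b_s\le C\,(b_{s/2}+b_s+b_{2s})^{1/2}\quad(s\le R/8),\qquad b_{R/4}\le Cr^3 .
\]
So $b_*=\max_{s\le R/4}b_s(1+s/r)^{-3}$ obeys $b_*\le C+C\sqrt{b_*}$. It follows that $\|O_s\|_q\le Cs^{-1/2}$ for $s\le4r$.

By the maximum principle, $G_{2r}(z,0)\le h(z)-\min_{|z'|=2r+1}h(z')$, which is at most the sum of the $O_s$ with $|z|/2\le s\le4r$. Monotonicity in the domain and translation invariance now give $\|G_r(z,z')\|_q\le C(1+|z-z'|)^{-1/2}$. The squares of these bounds sum to at most $Cr^3$ over $z,z'\in Q_r$. Bounding the operator norm by the Hilbert--Schmidt norm proves \eqref{G}.

\subsection{Disorder-averaged mean-squared displacement}

\paragraph{Upper bound.} Fix $\lambda\le1$ and write $D=D_0(\lambda)$. The function $h(z)=x+u(z)$ solves $Lh=\lambda u$. For an integer $s\le\lambda^{-2/3}$, put $v=-\lambda G_{16s}u$, so that $h-v$ is harmonic in $Q_{16s}$. Define
\[
Z=s^{-2}\Big(\En(h;Q_{16s})+\lambda\sum_{Q_{16s}}u^2\Big),\qquad\Lambda=1+s^{-3/2}\|G_{16s}\|_{\rm op}.
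\]
By \eqref{D0}, $\E Z\le C(1+D)$. By \eqref{sums} and $\lambda s^{3/2}\le1$, we have $\En(v;\mathbb Z^2)\le4\Lambda s^2Z$ and $\sum v^2\le\Lambda^2s^{7/2}Z$. Applying \eqref{K} to $h-v$ at scale $2s$ gives
\[
s^{-2}\sum_{z\in Q_s}|u(z)-u(z-se_y)|^2\le C\,(K_{2s}^2\Lambda+\Lambda^2)\,s^{3/2}Z .
\]
Raise this to the power $3/4$ and average. Use Jensen's inequality and stationarity on the left, and H\"older's inequality with \eqref{Kmom} and \eqref{G} on the right. The result is
\begin{equation}\label{incr}
\|u(0)-u(-se_y)\|_{3/2}\le Cs^{3/4}\sqrt{1+D}.
\end{equation}

Let $\hat\zeta_s=s^{-1}(\zeta_0+\dots+\zeta_{s-1})$, so that $\|\hat\zeta_s\|_3\le Cs^{-1/2}$. By stationarity and \eqref{incr},
\[
\E[(\hat\zeta_s-\hat\zeta_{2s})u]=\tfrac12\E\big[\hat\zeta_s\,(u(0)-u(-se_y))\big]\le Cs^{1/4}\sqrt{1+D}.
\]
Sum over dyadic $s$ below the largest power of two $S\le\lambda^{-2/3}$. By \eqref{D0}, the remainder obeys $\E[\hat\zeta_Su]\le(D/(\lambda S))^{1/2}$. Altogether $D\le C\lambda^{-1/6}\sqrt{1+D}$, which is the upper bound in \eqref{free}. By \eqref{up} and symmetry, both coordinates of the TP satisfy $\E X_t^2=\E Y_t^2\le Ct^{4/3}$ for $t\ge1$.

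\paragraph{Lower bound.} We use the Cram\'er--Rao argument. A related perturbation of the stationary law is used for the one-dimensional exclusion process in Ref.~\cite{BS}.

Let $\mathcal R_t$ be the set of streets visited up to time $t\ge1$. The increments of $Y$ are stationary, so a dyadic decomposition gives
\[
\Big\|\max_{k\le2^n}|Y_k|\Big\|_2\le C\sum_{j\le n}2^{(n-j)/2}\,2^{2j/3}\le C2^{2n/3},
\]
with $k$ running over integers. The largest number of jumps in one of the first $\lceil t\rceil$ unit time intervals has $L^2$ norm at most $C\sqrt t$. Hence $\E|\mathcal R_t|\le Ct^{2/3}$.

Now give the street arrows mean $b$. The pattern seen from the TP is still stationary, so the mean of $X_t$ is exactly $bt/2$. The joint law of the trajectory and of the arrows of the visited streets has density $\prod_{y\in\mathcal R_t}(1+b\zeta_y)$ with respect to the unbiased law. We may differentiate under the average, since $|\mathcal R_t|$ has Poisson tails. Put $V=\sum_{y\in\mathcal R_t}\zeta_y$. At $b=0$, the first derivative of the mean of $X_t$ gives $\E[X_tV]=t/2$. The second derivative of the total mass gives $\E V^2=\E|\mathcal R_t|$. Therefore
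\[
\E X_t^2\ge\frac{t^2}{4\,\E|\mathcal R_t|}\ge ct^{4/3}.
\]
Together with \eqref{up}, this completes the proof of \eqref{free}.

\section{Tracer particle dynamics on a populated lattice}\label{crowd}

\subsection{Comparison with a single tracer particle}

We now show that
\begin{equation}\label{comp}
\nu+D_\rho(\nu\lambda)\asymp\nu\,\big(1+D_0(\lambda)\big)\qquad\text{for }0<\lambda\le1/\ln(e/\nu).
\end{equation}
This does not use Section \ref{single}. The idea is that blocking both exits of a site only delays the TP. Its choice of direction is affected only through the difference of two occupation variables, and such a difference is controlled by nearby LG jumps.

Put $\mu=\nu\lambda$, $D_\rho=D_\rho(\mu)$ and $D_0=D_0(\lambda)$. Let $z_1=-\zeta_0e_x$ and $z_2=-\eta_0e_y$ be the two upstream neighbours of the TP, and let $\Delta=u^*(z_2)-u^*(0)$. Since $u^*$ depends only on the arrows,
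\[
\LL^*u^*=\tfrac12\sum_{i=1,2}\sigma_{z_i}\big(u^*(z_i)-u^*(0)\big)=\sigma_{z_1}L^*u^*+\tfrac12\Delta\,(\sigma_{z_2}-\sigma_{z_1}).
\]
Inserting $L^*u^*=\lambda u^*-\zeta_0/2$, we get $(\mu-\LL^*)u^*=\Phi-\Xi$, where
\begin{equation}\label{Xi}
\Xi=\tfrac12\zeta_0(\sigma_{-z_1}-\sigma_{z_1})+\tfrac12\Delta\,(\sigma_{z_2}-\sigma_{z_1})+\lambda u^*(\sigma_{z_1}-\nu).
\end{equation}
Multiply by $U$ and average. The left-hand side becomes $\E[u^*\Phi]=\nu D_0$, because vacancies and arrows are independent. We obtain the exact identity
\begin{equation}\label{exact}
D_\rho-\nu D_0=\E[\Xi U].
\end{equation}

To estimate the right-hand side, let $a_e$ be functions of the arrows, indexed by finitely many bonds $e=\{z,z'\}$ that avoid the origin. Exchanging $\sigma_z$ and $\sigma_{z'}$ shows that
\[
\E[a_e(\sigma_z-\sigma_{z'})U]=\tfrac12\E[a_e(\sigma_z-\sigma_{z'})(U-U^e)].
\]
Since $\E(\sigma_z-\sigma_{z'})^2=2\rho\nu$, the Cauchy--Schwarz inequality and \eqref{Drho} give
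\begin{equation}\label{dip}
\Big|\sum_e\E[a_e(\sigma_z-\sigma_{z'})U]\Big|^2\le4\rho\nu D_\rho\sum_e\E a_e^2 .
\end{equation}

Any two neighbours of the origin are joined by a path of at most four bonds that avoids the origin. Also $\E\Delta^2\le4D_0$, by \eqref{D0}. By \eqref{dip}, the first two terms of \eqref{Xi} contribute at most $C\sqrt{\rho\nu(1+D_0)D_\rho}$ to \eqref{exact}.

The last term needs more care when vacancies are rare. Put $n=\lceil1/\nu\rceil$ and consider the quadrant $\{z_1-i\zeta_0e_x+je_y:\ i,j\ge0\}$, which avoids the origin. Let $\hat\sigma$ be the mean of $\sigma$ over its $n$ sites with $i+j=n-1$. Run P\'olya's urn from the corner \cite{LP}: from $(i,j)$, increase $i$ with probability $(i+1)/(i+j+2)$, and otherwise increase $j$. The position after $k$ steps is uniform on its diagonal. The probabilities $\pi_e$ of traversing the bonds in the next step are thus at most $1/(k+1)$, and they sum to one. Averaging the telescoping sum along the path gives
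\[
\sigma_{z_1}-\hat\sigma=\sum_e\pi_e(\sigma_z-\sigma_{z'}),\qquad\sum_e\pi_e^2\le\sum_{k=1}^{n-1}\frac1k\le\ln(e/\nu).
\]
Recall that $\lambda\E(u^*)^2\le D_0$ and $\mu\E U^2\le D_\rho$. Using \eqref{dip} in the first line and Cauchy--Schwarz in the second, we find
\begin{align*}
\big|\E[\lambda u^*(\sigma_{z_1}-\hat\sigma)U]\big|^2&\le4\rho\nu D_\rho\,\lambda D_0\ln(e/\nu)\le4\rho\nu D_0D_\rho,\\
\big|\E[\lambda u^*(\hat\sigma-\nu)U]\big|^2&\le\lambda D_0\,\frac{\rho\nu}{n}\,\frac{D_\rho}{\nu\lambda}\le\rho\nu D_0D_\rho .
\end{align*}

Collecting the terms,
\[
|D_\rho-\nu D_0|\le C\sqrt{\rho\,\nu(1+D_0)\,D_\rho}\,.
\]
So the positive numbers $A=\nu+D_\rho$ and $B=\nu(1+D_0)$ satisfy $|A-B|\le C\sqrt{AB}$. This bounds $A/B$ above and below, and proves \eqref{comp}.

\subsection{Disorder-averaged mean-squared displacement}\label{final}

Let $\tau=\nu t\ge\ln(e/\nu)$. In particular $\tau\ge1$. By \eqref{free} and \eqref{comp}, for every $M\ge1$,
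\begin{equation}\label{scale}
Mt\,\big(\nu+D_\rho(1/(Mt))\big)\asymp(M\tau)^{4/3}.
\end{equation}
With $M=1$, the bound \eqref{up} gives $\sup_{s\le t}\E X_s^2\le C\tau^{4/3}$. This is the upper bound in \eqref{main}.

For the lower bound, divide $[0,s]$ into intervals of length $t$ and a remainder. Stationarity gives $\|X_s\|_2\le(s/t)\|X_t\|_2+C\tau^{2/3}$ for all $s$. Insert this into \eqref{low} with $\mu=1/(Mt)$, and use \eqref{scale}:
\[
c\,(M\tau)^{4/3}\le4M^2\,\E X_t^2+C\tau^{4/3}+2M\tau .
\]
For a large absolute constant $M$, the last two terms are at most half of the left-hand side. Hence $\E X_t^2\ge c\tau^{4/3}$, and \eqref{main} is proved.

\subsection{Higher dimensions}

The derivation of \eqref{comp} applies to any translation-invariant law of the line orientations on $\mathbb Z^d$, $d\ge2$, with constants depending only on $d$. The jump rates become $1/d$, and the middle term of \eqref{Xi} becomes a sum over the $d-1$ transverse directions.

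For the cubic random Manhattan lattice, Theorem 1.1 of Ref.~\cite{Nguyen} states that the DA MSD of a single TP is asymptotic to a positive constant times $t\sqrt{\ln t}$. By the three-dimensional versions of \eqref{up} and \eqref{low} at $\rho=0$, this gives $1+D_0(\lambda)\asymp\sqrt{\ln(e/\lambda)}$. The argument of Section \ref{final}, with $\tau\sqrt{\ln(e\tau)}$ in place of $\tau^{4/3}$, then shows that in three-dimensional Model B,
\[
\big\langle\overline{X_t^2}\big\rangle\asymp\tau\sqrt{\ln(e\tau)},\qquad\tau=(1-\rho)t\ge\ln\frac e{1-\rho}.
\]

\section{Conclusions}\label{conc}

We have proved that the DA MSD of a TP in Model B on the square random Manhattan lattice is of order $((1-\rho)t)^{4/3}$, uniformly in the density. This establishes the dynamical exponent $4/3$ at every density below one. It also shows that the amplitude vanishes with exponent exactly $4/3$ as the lattice fills up. Both were observed numerically in Ref.~\cite{MNOV}. At $\rho=0$ the result closes the gap between the exponents $5/4$ and $3/2$ of Ref.~\cite{LTV}. The comparison \eqref{comp} shows that the rescaling of time by $1-\rho$ is correct up to bounded factors for any statistically homogeneous pattern of line orientations.

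Several questions remain open. We have not shown that $\langle\overline{X_t^2}\rangle/((1-\rho)t)^{4/3}$ converges, nor that its limit is independent of $\rho$, as the fit in Ref.~\cite{MNOV} suggests. We have not studied the tails of the distribution of the TP position. Model A is also outside our method, because there the product measure is not stationary for the environment seen from the TP.

\end{document}
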